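# The exact smoothness of the pressure in the Dobrushin uniqueness region

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how smooth the pressure of a classical lattice system with many-body interactions is at high temperature. In the Dobrushin uniqueness region, where Gross established two continuous derivatives, the pressure has four, and it can fail to have a fifth at every point of an interval of temperatures. More generally, if the $r$-body terms are summable with weight $r^a$, $a\ge1$, the exact order of smoothness is $2a+2$. We also find the exact Gevrey class for stretched exponential weights, and show that every subexponential weight admits a real interaction whose pressure is nowhere analytic at high temperature.

## 1. Introduction and main results

We find, for lattice systems satisfying Dobrushin's uniqueness condition, necessary and sufficient conditions on the decay of many-body terms for the pressure to be of class $C^k$, of a Gevrey class, or analytic. The main tool is a complex zero-free region for the partition function, of width of order $r^{-1/2}$ when each term involves at most $r$ spins.

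**(1.1) The setup.** Let $(E,\lambda)$ be a standard Borel probability space and let $\sigma=(\sigma_x)\in E^{\mathbb Z^d}$ denote a configuration of spins. An *interaction* is a family $\Phi=(\Phi_X)$, indexed by non-empty finite sets $X\subset\mathbb Z^d$, where $\Phi_X$ is a bounded measurable function of the spins in $X$. Unless stated otherwise, interactions are real and translation invariant. We write $\|\cdot\|$ for the supremum norm. A weight $h:\{1,2,\ldots\}\to[1,\infty)$ defines the Banach space $\mathcal B_h$ with the norm
$$\|\Phi\|_h=\sum_{X\ni0}h(|X|)\,\|\Phi_X\|.$$
For $h(r)=r^a$ we write $\mathcal B_a$ and $\|\Phi\|_a$.

For a finite $V\subset\mathbb Z^d$, let $\mathbf E_V$ denote integration over the spins in $V$ with respect to $\lambda^V$, and let
$$H_V=\sum_{X\cap V\ne\emptyset}\Phi_X,\qquad Z_V=\mathbf E_V e^{H_V},\qquad \mu_Vf=\frac{\mathbf E_V\left(fe^{H_V}\right)}{Z_V}.$$
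Thus $Z_V$ and $\mu_Vf$ are functions of the spins outside $V$. When needed, we show the interaction as a superscript. For $\Phi\in\mathcal B_0$, the *pressure*
$$P(\Phi)=\lim |V|^{-1}\ln Z_V$$
exists along growing cubes, does not depend on the outside spins, and satisfies
$$|P(\Phi)-P(\Phi')|\le\sum_{X\ni0}\frac{\|\Phi_X-\Phi'_X\|}{|X|},\tag{1.1.1}$$
see Chapters 15 and 16 of [Ge11].

Let $c_{xy}$ be the largest total variation distance between the laws of $\sigma_x$ under $\mu_{\{x\}}$, for two outside configurations that differ only at $y$. The *Dobrushin uniqueness region* [Do68] is
$$\mathcal D=\Bigl\{\Phi\in\mathcal B_1:\ c(\Phi)<1\Bigr\},\qquad\text{where}\quad c(\Phi)=\sum_yc_{0y}.$$
It contains the open unit ball of $\mathcal B_1$, so every $\Phi\in\mathcal B_1$ enters it at high temperature.

How smooth is $P$ on $\mathcal D$? Gross [Gr81] proved that it is of class $C^2$, see also [Kü82], [EZ95] and [BK96]. Prakash [Pr83], confirming a conjecture of Gross, obtained higher derivatives at the price of one more power of $|X|$ for each, that is, $C^{a+1}$ in $\mathcal B_a$ for integer $a$. For exponential weights, $P$ is analytic near $0$ [Is76] and near completely analytic interactions of finite range [DM88a]. For subexponential weights, Dobrushin and Martirosyan [DM88b] found arbitrarily small complex interactions whose partition functions vanish along a sequence of cubes. This excludes analyticity uniformly in the volume, see the discussions in [EF89], Section 2.6.7 of [EFS93] and Section 2.3 of [BK96]. These results leave the actual order of smoothness undetermined.

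Our positive result holds under a condition weaker than Dobrushin's. Let $\operatorname{osc}_yf$ be the supremum of $|f(\sigma)-f(\sigma')|$ over the pairs $\sigma,\sigma'$ that differ only at $y$. For $x\in V$, the density of the spin $\sigma_x$ under $\mu_V$ is
$$\rho_{V,x}=\frac{\mathbf E_{V\setminus x}\,e^{H_V}}{Z_V}.$$
For $y\ne0$, let
$$I_\Phi(y)=\sup\bigl\{\operatorname{osc}_y\ln\rho_{V,0}:\ V\text{ finite},\ 0\in V,\ y\notin V\bigr\}.$$
We call $\Phi\in\mathcal B_0$ *strongly mixing* if $\sum_{y\ne0}I_\Phi(y)<\infty$. Completely analytic interactions [DS87] are examples, since for them $I_\Phi$ decays exponentially.

Derivatives $P^{(k)}$ are understood in the sense of Fréchet. For non-integer $\gamma$, class $C^\gamma$ means that the derivative of order $\lfloor\gamma\rfloor$ is locally Hölder with exponent $\gamma-\lfloor\gamma\rfloor$. *Gevrey class* $g\ge1$ means that locally $\|P^{(k)}\|\le C^k(k!)^g$ for all $k\ge1$, so class $1$ is analyticity.

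**(1.2) Theorem.** *Let $\Phi^*$ be strongly mixing.*

1. *If $\Phi^*\in\mathcal B_a$ for some $a\ge1/2$, then $P$ is of class $C^{2a+2}$ in a neighborhood of $\Phi^*$ in $\mathcal B_a$.*
2. *If $\Phi^*\in\mathcal B_h$ for $h(r)=\exp\{\kappa r^\alpha\}$, where $\kappa>0$ and $0<\alpha\le1$, then $P$ is of Gevrey class $(1+\alpha)/(2\alpha)$ in a neighborhood of $\Phi^*$ in $\mathcal B_h$.*

**(1.3) Theorem.** *Every $\Phi\in\mathcal D$ is strongly mixing. Consequently, the pressure is four times continuously differentiable on $\mathcal D$.*

Since the Gibbs state is the derivative of the pressure, expectations of local observables are of class $C^3$ on $\mathcal D$. We prove Theorem 1.2 in Section 2 and Theorem 1.3 in Section 3.

The next result gives the matching examples, with the temperature as the only variable.

**(1.4) Theorem.** *Let $d\ge1$, let $\lambda$ be uniform on $E=\{-1,1\}$, and let $h(r)\ge r$ be a weight. In each of the two cases below there is a $\Phi\in\mathcal B_h$ such that $\beta\Phi\in\mathcal D$ for all $0\le\beta\le1$ and $p(\beta)=P(\beta\Phi)$ has the stated property.*

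1. *If $\liminf_{r\to\infty}h(r)\,r^{1-\gamma/2}=0$, then at no $\beta\in(0,1)$ is there a polynomial $q$ with $p(\beta+t)=q(t)+O(|t|^\gamma)$ as $t\to0$.*
2. *If $g\ge1$ and $\liminf_{r\to\infty}r^{-1}(\ln h(r))^{2g-1}=0$, then $p$ is not of Gevrey class $g$ on any open subinterval of $(0,1)$.*

With $h(r)=r$ and $\gamma=5$, we get a ray in $\mathcal D$ along which the pressure is nowhere five times differentiable. With $g=1$, we get a nowhere analytic infinite-volume pressure for every subexponential weight.

Together, Theorems 1.2–1.4 answer the question for all weights $h(r)\ge r$. For $\pm1$ spins, the pressure on $\mathcal D\cap\mathcal B_h$ is
$$\begin{aligned}&\text{of class }C^\gamma&&\text{if and only if}\quad\liminf h(r)\,r^{1-\gamma/2}>0,\\&\text{of Gevrey class }g&&\text{if and only if}\quad\liminf r^{-1}(\ln h(r))^{2g-1}>0,\end{aligned}$$
and the sufficiency holds for every spin space. We prove Theorem 1.4 in Section 4.

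Both directions rest on the following result, proved in Section 5.

**(1.5) Theorem.** *Let $\Phi^*\in\mathcal B_{1/2}$ be strongly mixing. Then there is an $\epsilon\in(0,1/2)$ with the following property. Let $0<s\le\epsilon$, let $\Phi$ be a real interaction such that*
$$\|\Phi-\Phi^*\|_{1/2}\le\epsilon\qquad\text{and}\qquad\sum_{X\ni0}|X|^{1/2}\bigl(e^{s|X|}-1\bigr)\|\Phi_X\|\le\epsilon,$$
*and let $\Psi$ be a complex interaction, not necessarily translation invariant, such that*
$$\sup_x\sum_{X\ni x}e^{s|X|}\|\Psi_X\|\le\epsilon\sqrt s.$$
*Then for all finite $V$ and all outside spins we have $Z_V^{\Phi+\Psi}\ne0$, and*
$$\bigl|\mu_V^{\Phi+\Psi}f\bigr|\le e^{sn}\|f\|$$
*for every bounded measurable function $f$ of $n$ spins.*

If all terms involve at most $r$ spins, we can take $s$ of order $1/r$ and get a zero-free region of width of order $r^{-1/2}$. Around a product measure, this width was obtained by Barvinok [Ba24]. We borrow from that paper the induction on the set of integrated spins, and the observation that $r$ complex errors of size $r^{-1/2}$ cost only a constant factor. The new point is that the real interaction $\Phi$ need not be small. To handle it, we use finite windows in the spirit of [DS87].

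The exponent $2a+2$ arises as follows. Terms with about $r$ spins contribute $O(r^{-1-a})$ to the pressure. Their contribution extends holomorphically to distance about $r^{-1/2}$, so each derivative costs a factor $\sqrt r$.

## 2. From zero-free regions to derivatives

Here we deduce Theorem 1.2 from Theorem 1.5. The argument follows the pattern of Bernstein's inverse theorem in approximation theory.

**(2.1) Splitting the pressure.** We treat both parts at once, putting $h(r)=r^a$ and $\alpha=0$ in Part (1). Let $\epsilon$ be as in Theorem 1.5. We choose $0<\theta\le\epsilon$, with $\theta\le\kappa/2$ in Part (2), and then $C_0\ge1$, so that
$$\sqrt r\,\bigl(e^{\theta r^\alpha}-1\bigr)\le\frac{\epsilon\,h(r)}{\|\Phi^*\|_h+1}\quad\text{and}\quad\sqrt r\,e^{\theta r^\alpha}\le C_0h(r)\quad\text{for all }r\ge1.\tag{2.1.1}$$
Let $\mathcal U\subset\mathcal B_h$ be the open ball of radius $\epsilon/(2C_0)$ centered at $\Phi^*$. We choose $r_0\ge1$ so that the terms with $|X|>r_0$ contribute at most $\epsilon/2$ to $\|\Phi^*\|_{1/2}$, and put
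$$r_j=2^jr_0,\qquad s_j=\theta r_j^{\alpha-1},\qquad\zeta_j=\epsilon\sqrt{s_j}/C_0.$$

Let $T_j$ be the operator that deletes all terms with $|X|>r_j$. By (1.1.1),
$$P=\sum_{j\ge0}F_j,\qquad\text{where}\quad F_0=P\circ T_0\quad\text{and}\quad F_j=P\circ T_j-P\circ T_{j-1}\ \text{ for }j\ge1.$$

Let $\Phi\in\mathcal U$, and let $\Psi$ be complex and translation invariant with $\|\Psi\|_h<\zeta_j$. Let $T=T_0$ if $j=0$, and $T=T_{j,t}=(1-t)T_{j-1}+tT_j$ with $0\le t\le1$ if $j\ge1$. Then $\|T\Phi-\Phi^*\|_{1/2}\le\epsilon$. Moreover, $s_j|X|\le\theta|X|^\alpha$ whenever $|X|\le r_j$. Hence, by (2.1.1), Theorem 1.5 applies to the pair $T\Phi$, $T\Psi$ with $s=s_j$.

**(2.2) Lemma.** *The functions $F_j$ are real analytic on $\mathcal U$, and for $k\ge1$ we have*
$$\bigl\|F_j^{(k)}(\Phi)\bigr\|\le(k/\zeta_j)^k\,M_j(\Phi).$$
*Here $M_0(\Phi)=\|\Phi\|_0+1$, and for $j\ge1$,*
$$M_j(\Phi)=\Bigl(\|(T_j-T_{j-1})\Phi\|_h+\zeta_j\Bigr)\sup_{r>r_{j-1}}\frac{e^{\theta r^\alpha}}{r\,h(r)}.$$

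*Proof.* As in [Ba26], we estimate the change of $\ln Z$ by integrating complex expectations along a segment. Let $j\ge1$. We fix $\Phi\in\mathcal U$ and a configuration of outside spins. For a cube $V$ and $\Gamma=\Phi+\Psi$ with $\|\Psi\|_h<\zeta_j$, let
$$F_{j,V}(\Gamma)=\frac1{|V|}\int_0^1\sum_{\substack{X\cap V\ne\emptyset\\ r_{j-1}<|X|\le r_j}}\mu_V^{T_{j,t}\Gamma}(\Gamma_X)\,dt.$$
For real $\Gamma$ this equals $|V|^{-1}\bigl(\ln Z_V^{T_j\Gamma}-\ln Z_V^{T_{j-1}\Gamma}\bigr)$, which tends to $F_j(\Gamma)$. By Theorem 1.5, $F_{j,V}$ is holomorphic in $\Psi$ and
$$|F_{j,V}(\Gamma)|\le\sum_{\substack{X\ni0\\ r_{j-1}<|X|\le r_j}}\frac{e^{\theta|X|^\alpha}\|\Gamma_X\|}{|X|}\cdot\frac{n(X,V)}{|V|},$$
where $n(X,V)$ is the number of translates of $X$ that meet $V$. The last ratio is at most $|X|$ and tends to $1$ as $V$ grows. So the functions $F_{j,V}$ are uniformly bounded, and by dominated convergence $\limsup_V|F_{j,V}(\Gamma)|\le M_j(\Phi)$.

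We apply Vitali's theorem in the complex span of any finite set of real interactions. It shows that $F_{j,V}$ converges on the whole complex ball, to a function that is bounded by $M_j(\Phi)$ and holomorphic on finite-dimensional slices. Such a function is holomorphic, see Section 8 of [Mu86]. The Cauchy estimate on a polydisc with $k$ radii $\zeta_j/k$ gives the bound.

For $j=0$ we argue in the same way with
$$F_{0,V}(\Phi+\Psi)=\frac1{|V|}\Bigl(\ln Z_V^{T_0\Phi}+\int_0^1\sum_{X\cap V\ne\emptyset,\ |X|\le r_0}\mu_V^{T_0(\Phi+t\Psi)}(\Psi_X)\,dt\Bigr),$$
which is bounded by $\|\Phi\|_0+1$. ∎

**(2.3) Proof of Theorem 1.2.** In Part (1), $\zeta_j$ is a constant multiple of $r_j^{-1/2}$. For $j\ge1$, Lemma 2.2 gives
$$\bigl\|F_j^{(k)}(\Phi)\bigr\|\le C_k\,r_j^{k/2-1-a}\Bigl(\|(T_j-T_{j-1})\Phi\|_a+r_j^{-1/2}\Bigr)\quad\text{on }\mathcal U.\tag{2.3.1}$$
If $k\le2a+2$, the sum of (2.3.1) over $j>J$ is at most
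$$C_k\Bigl(\|\Phi-T_J\Phi\|_a+3r_J^{-1/2}\Bigr).$$
This tends to $0$ uniformly on compact subsets of $\mathcal U$. Hence $\sum_jF_j^{(k)}$ is continuous and can be integrated term by term along segments. By induction on $k$, it is the $k$-th Fréchet derivative of $P$.

Suppose that $2a+2=k+\omega$ with $0<\omega<1$. Using (2.3.1) for $k$ and for $k+1$, we obtain for $\Phi,\Phi'\in\mathcal U$ at distance $t$
$$\bigl\|P^{(k)}(\Phi)-P^{(k)}(\Phi')\bigr\|\le C\sum_j\min\bigl\{r_j^{-\omega/2},\ t\,r_j^{(1-\omega)/2}\bigr\}=O(t^\omega).$$
This proves Part (1).

In Part (2), we have $M_j\le C\exp\{-\kappa r_j^\alpha/4\}$ on $\mathcal U$. Therefore, with constants independent of $k\ge1$,
$$\sum_j\sup_{\mathcal U}\bigl\|F_j^{(k)}\bigr\|\le(Ck)^k\Bigl(\sup_{r>0}r^{k(1-\alpha)/2}e^{-\kappa r^\alpha/8}\Bigr)\sum_je^{-\kappa r_j^\alpha/8}\le (C')^k\,k^{k(1+\alpha)/(2\alpha)}.$$
Since $k^k\le e^kk!$, Part (2) follows. ∎

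## 3. Applications to the Dobrushin region

We collect the classical facts that we need. For $\Phi\in\mathcal D$, let $K=(K_{xy})$ be the sum of all powers of the matrix $(c_{xy})$, starting with the identity. Its row sums equal $1/(1-c(\Phi))$.

**(3.1) Theorem.** *The set $\mathcal D$ is open in $\mathcal B_1$, and $c(\Phi)\le\sum_{X\ni0}(|X|-1)\|\Phi_X\|$. Let $\Phi\in\mathcal D$, and let $f,f'$ be uniform limits of bounded real functions of finitely many spins.*

1. *For $y\notin V$ we have $\operatorname{osc}_y(\mu_Vf)\le\sum_x(\operatorname{osc}_xf)K_{xy}$. As $V$ grows, $\mu_Vf\to\mu^\Phi f$, where $\mu^\Phi$ is the unique Gibbs measure.*
2. *Under $\mu^\Phi$, we have $|\operatorname{Cov}(f,f')|\le\frac14\sum_{x,y}(\operatorname{osc}_xf)K_{xy}(\operatorname{osc}_yf')$.*
3. *If $\Xi\in\mathcal B_1$ and $f$ depends on finitely many spins, then at $t=0$,*
$$\frac d{dt}P(\Phi+t\Xi)=\sum_{X\ni0}\frac{\mu^\Phi(\Xi_X)}{|X|},\qquad\frac d{dt}\mu^{\Phi+t\Xi}f=\sum_X\operatorname{Cov}(f,\Xi_X).$$

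*Proof.* The bound on $c(\Phi)$ is from [Si79]. Part (1) is Dobrushin's comparison theorem, Part (2) is Föllmer's estimate [Fö82], and Part (3) and the openness go back to [Gr81]. See Chapters 8 and 16 of [Ge11]. ∎

We also use the identity
$$\frac1{\rho_{V,x}}=\mu_{V\setminus x}\,G_x,\qquad\text{where}\quad G_x=e^{-H_{\{x\}}}\,\mathbf E_{\{x\}}e^{H_{\{x\}}}.\tag{3.1.1}$$
It holds because $G_xe^{H_V}=\mathbf E_{\{x\}}e^{H_V}$, while $H_V-H_{V\setminus x}$ does not depend on the spins in $V\setminus x$.

**(3.2) Proof of Theorem 1.3.** Let $M=\|\Phi\|_0$. Then
$$G_0\ge e^{-2M}\qquad\text{and}\qquad\operatorname{osc}_xG_0\le4e^{2M}\sum_{X\ni0,x}\|\Phi_X\|.$$
By (3.1.1) and Part (1) of Theorem 3.1,
$$I_\Phi(y)\le e^{2M}\sum_x(\operatorname{osc}_xG_0)K_{xy},\qquad\text{so}\qquad\sum_{y\ne0}I_\Phi(y)\le\frac{4e^{4M}\|\Phi\|_1}{1-c(\Phi)}<\infty.$$
It remains to apply Theorem 1.2 with $a=1$. ∎

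## 4. Interactions with non-smooth pressure

In this section $E=\{-1,1\}$, $\eta=1/100$ and $S_X=\sum_{x\in X}\sigma_x$. We call an interaction $\Gamma$ *admissible* if
$$\Gamma_{\{x\}}=\sigma_x\qquad\text{and}\qquad\sum_{X\ni0,\ |X|\ge2}|X|\,\|\Gamma_X\|\le\eta.$$
In that case $c(\beta\Gamma)\le\eta$ for $0\le\beta\le1$. By Part (2) of Theorem 3.1, under $\mu^{\beta\Gamma}$ every interaction $\Xi$ satisfies
$$\sum_X|\operatorname{Cov}(f,\Xi_X)|\le\|\Xi\|_0\sum_x\operatorname{osc}_xf.\tag{4.0.1}$$

We will build the pressure like a Weierstrass function, adding one fast oscillation at a time.

**(4.1) Lemma.** *Let $\Gamma$ be admissible and of finite range, and let $m(\beta)=\mu^{\beta\Gamma}(\sigma_0)$. Then $m'(\beta)\ge1/3$ on $[0,1]$. Moreover, there is a $z_0>0$ such that for every finite $X$, all $0\le\beta\le1$ and all complex $|z|<z_0$,*
$$\mu^{\beta\Gamma}\bigl(e^{zS_X}\bigr)=e^{L(\beta,z)},$$
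*where $L$ is continuous and*
$$\bigl|L(\beta,z)-z|X|m(\beta)\bigr|\le2|X||z|^2/z_0.$$

*Proof.* Given the other spins, the field acting on $\sigma_0$ is at most $1+\eta$ in absolute value. So $\operatorname{Var}\sigma_0\ge1-\tanh^2(1.01)>0.41$. By Theorem 3.1 and (4.0.1),
$$m'(\beta)=\sum_X\operatorname{Cov}(\sigma_0,\Gamma_X)\ge0.41-\frac\eta{1-\eta}-2\eta\ge\frac13.$$

We apply Theorem 1.5 near each point of the compact segment $\{\beta\Gamma:0\le\beta\le1\}$. The perturbation is $\Psi_{\{x\}}=z\sigma_x$ for $x\in X$, with no other terms. We obtain a $z_0>0$, independent of $\beta$, $X$ and $V\supset X$, such that $\mu_V^{\beta\Gamma}(e^{zS_X})$ has a holomorphic logarithm on $|z|<z_0$. This logarithm vanishes at $0$ and its derivative is bounded by $2|X|$.

These properties pass to the limit in $V$, which defines $L$. Since $\partial_zL(\beta,0)=|X|m(\beta)$, the Schwarz lemma gives
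$$\bigl|\partial_zL(\beta,z)-|X|m(\beta)\bigr|\le4|X||z|/z_0,$$
and we integrate in $z$. Finally, $L$ is continuous because $\mu^{\beta\Gamma}(e^{zS_X})$ is jointly continuous and non-zero. ∎

Given integers $r\ge2$, $N\ge1$ and a real $w>0$, we define the interaction $\Xi=\Xi(r,N,w)$ by
$$\Xi_X=w\cos\Bigl(\sqrt{N/r}\ S_X\Bigr)$$
if $X$ consists of $r$ consecutive sites in the first coordinate direction, and by $\Xi_X=0$ otherwise. Then $\|\Xi\|_h\le r\,h(r)\,w$.

**(4.2) Lemma.** *For every admissible $\Gamma$ of finite range there is a $C\ge1$ with the following property. Let $\Xi=\Xi(r,N,w)$, where $r^2w\le e^{-CN}$ and $\Gamma+\Xi$ is admissible. Then every interval*
$$\Bigl[\beta_*,\ \beta_*+C\sqrt{N/r}\Bigr]\subset(0,1)$$
*contains $N+1$ increasing points at which*
$$\Delta(\beta)=P(\beta\Gamma+\beta\Xi)-P(\beta\Gamma)$$
*alternates in sign and satisfies $|\Delta|\ge\beta_*we^{-CN}$.*

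*Proof.* Let $C_1=2/z_0$, $C=6C_1+20$ and $\tau=\sqrt{N/r}$. Since the interval lies in $(0,1)$, we have $\tau<1/C<z_0$. Let $\varphi=\cos(\tau S_X)$ for one of the segments $X$. By Part (3) of Theorem 3.1 and (4.0.1),
$$\Delta(\beta)=\beta w\int_0^1\mu^{\beta\Gamma+t\beta\Xi}(\varphi)\,dt\quad\text{and}\quad\bigl|\mu^{\beta\Gamma+t\beta\Xi}(\varphi)-\mu^{\beta\Gamma}(\varphi)\bigr|\le2r^2w\le2e^{-CN}.\tag{4.2.1}$$

By Lemma 4.1,
$$\mu^{\beta\Gamma}(\varphi)=\Re\,e^{L(\beta,i\tau)}\qquad\text{and}\qquad|L(\beta,i\tau)-i\tau r\,m(\beta)|\le C_1N.$$
Between the endpoints of the interval, $\Im L(\beta,i\tau)$ increases by at least $CN/3-2C_1N\ge\pi(N+1)$. Hence it passes through $N+1$ consecutive multiples of $\pi$ at increasing points. At those points $\mu^{\beta\Gamma}(\varphi)$ alternates in sign and has absolute value at least $e^{-C_1N}\ge3e^{-CN}$. Now (4.2.1) completes the proof. ∎

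**(4.3) Proof of Theorem 1.4.** We construct admissible interactions $\Gamma_j=\Gamma_{j-1}+\Xi(r_j,N_j,w_j)$ of finite range, where $\Gamma_0$ has only the one-site terms. We write $p_j(\beta)=P(\beta\Gamma_j)$ and put $A_0=1$.

Suppose that $\Gamma_{j-1}$ and $A_{j-1}\in(0,1]$ have been chosen. Let $C_j$ be the constant of Lemma 4.2 for $\Gamma_{j-1}$. By Theorems 1.2 and 1.3, $p_{j-1}$ is analytic near $[0,1]$. So there is a $K_j\ge1$ with
$$\bigl|p_{j-1}^{(N)}\bigr|\le N!\,K_j^N\quad\text{on }[0,1]\quad\text{for all }N\ge1.$$
For $r_j\ge3$ and $N_j$ to be chosen, let
$$w_j=\frac{2^{-j}\eta\,A_{j-1}\,e^{-C_jN_j}}{r_j\,h(r_j)},\qquad A_j=w_je^{-C_jN_j},\qquad\ell_j=C_j\sqrt{N_j/r_j}.$$

In Part (1), we put $N_j=\lceil\gamma\rceil$. Up to factors independent of $r_j$, the number $A_j$ equals $1/(r_jh(r_j))$ and $\ell_j$ equals $r_j^{-1/2}$. By the hypothesis on $h$, we can choose $r_j$ so that
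$$(K_j\ell_j)^\gamma\le A_j/j.\tag{4.3.1}$$

In Part (2), we put $N_j=\lceil\ln h(r_j)\rceil$. Since $r_jh(r_j)\le e^{2N_j}$, we have $A_j/j\ge e^{-C_j'N_j}$ with $C_j'$ independent of $r_j$. By the hypothesis on $h$, the quantity $N_j^{g-1}\ell_j$ can be made arbitrarily small. So we can choose $r_j$ so that
$$\bigl(jK_jN_j^{g-1}\ell_j\bigr)^{N_j}\le A_j/j.\tag{4.3.2}$$

In both cases $\ell_j\to0$ and $(K_j\ell_j)^{N_j}\le A_j/j$. Since $h(r)\ge r$, we have
$$r_j^2w_j\le r_jh(r_j)w_j\le2^{-j}\eta\,e^{-C_jN_j}.$$
Hence all $\Gamma_j$ are admissible, Lemma 4.2 applies at every step, and $\Gamma_j$ converges in $\mathcal B_h$ to an admissible $\Phi$. By (1.1.1),
$$|p-p_j|\le\sum_{i>j}w_i\le2^{-j}A_j\quad\text{on }[0,1].\tag{4.3.3}$$

Suppose that the conclusion fails at, or in a neighborhood of, some $\beta_*\in(0,1)$. Let $J_j=[\beta_*,\beta_*+\ell_j]$. Then on $J_j$ the function $p$ is within $o(A_j)$ of a polynomial of degree less than $N_j$. Indeed, in Part (1) the error is $O(\ell_j^\gamma)$, and we use (4.3.1). In Part (2) the Taylor remainder is at most $(KN_j^{g-1}\ell_j)^{N_j}$ for a fixed $K$, and we use (4.3.2).

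By Taylor's formula, $p_{j-1}$ is also within $A_j/j$ of such a polynomial on $J_j$. In view of (4.3.3), the difference $p_j-p_{j-1}$ is within $o(A_j)$ of a polynomial $q_j$ of degree less than $N_j$ on $J_j$. For large $j$, Lemma 4.2 then forces $q_j$ to take non-zero values of alternating signs at $N_j+1$ points, which is impossible. ∎

## 5. Proof of Theorem 1.5

We first compare a real interaction with its perturbation under explicit conditions. Let $0\in W\subset B$ be finite subsets of $\mathbb Z^d$, let $0\le s\le1/(2|B|)$ and let $0<\delta\le1$. Let $\Phi\in\mathcal B_0$ be real, and let $\Psi$ be complex and not necessarily translation invariant. We assume that
$$\sum_{y\in B\setminus W}I_\Phi(y)\le\frac1{10},\tag{5.0.1}$$
$$\sum_{X\cap W\ne\emptyset,\ X\not\subset B}|X|^{1/2}e^{s|X|}\|\Phi_X\|\le\frac1{100},\tag{5.0.2}$$
$$|W|\,\sup_x\sum_{X\ni x}e^{s|X|}\|\Psi_X\|\le\frac\delta{100},\tag{5.0.3}$$
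$$\text{either }\ \delta^2\le s\ \text{ or }\ \Psi\text{ is real.}\tag{5.0.4}$$
Symbols without a tilde refer to $\Phi$, and symbols with a tilde refer to $\Phi+\Psi$.

We establish the following statement by induction on $|V|$.

**(5.1) Claim.** *Under (5.0.1)–(5.0.4), for every finite $V$ we have $\inf|\tilde Z_V|>0$, and*
$$\Bigl|\frac{\tilde\rho_{V,x}}{\rho_{V,x}}-1\Bigr|\le\delta\qquad\text{for all }x\in V\text{ and all configurations.}$$

We use the consistency relation $\tilde\mu_V\tilde\mu_Uf=\tilde\mu_Vf$ for $U\subset V$. It is an algebraic identity, valid whenever the denominators are bounded away from $0$.

**(5.2) Lemma.** *Suppose that the conclusion of Claim 5.1 holds for $V$ and all its subsets. Fix the spins outside $V$. Let $f$ be a bounded function of the spins at $y_1,\ldots,y_n\in V$, and let $V_i=V\setminus\{y_1,\ldots,y_i\}$. Then*
$$|\tilde\mu_Vf|\le e^{sn}\|f\|,\tag{5.2.1}$$
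$$|\tilde\mu_Vf-\mu_Vf|\le2\delta\sqrt n\,e^{sn}\|f\|,\tag{5.2.2}$$
$$|\tilde\mu_Vf-\mu_Vf|\le\delta e^{sn}\sum_{i=1}^n\operatorname{osc}_{y_i}(\mu_{V_i}f).\tag{5.2.3}$$

*Proof.* Let
$$\xi_i=\frac{\tilde\rho_{V_{i-1},y_i}}{\rho_{V_{i-1},y_i}}-1.$$
This is a function of the spins at $y_1,\ldots,y_i$, and $|\xi_i|\le\delta$. Since both densities integrate to $1$, we have $\mu_{V_{i-1}}\xi_i=0$. Hence
$$\mu_{V_{i-1}}|1+\xi_i|^2\le1+\delta^2.$$

Let $\Pi=\prod_i(1+\xi_i)$. Then $\tilde\mu_Vf=\mu_V(\Pi f)$. Integrating out the spins in reverse order gives $\mu_V\Pi=1$ and $\mu_V|\Pi|^2\le e^{\delta^2n}$. Therefore $\mu_V|\Pi-1|^2\le\delta^2ne^{\delta^2n}$, and by the Cauchy–Schwarz inequality,
$$|\tilde\mu_Vf|\le e^{\delta^2n/2}\|f\|,\qquad|\tilde\mu_Vf-\mu_Vf|\le\delta\sqrt n\,e^{\delta^2n/2}\|f\|.$$
If $\delta^2\le s$, this proves (5.2.1) and (5.2.2). If $\Psi$ is real, then $\tilde\mu_V$ is a probability measure and (5.2.1) is obvious. In that case (5.2.2) follows from the last bound when $\delta^2n\le1$, and is trivial otherwise.

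Now let $f_i=\mu_{V_i}f$, so that $f_0=\mu_Vf$ and $f_n=f$. Then
$$\tilde\mu_Vf-\mu_Vf=\sum_{i=1}^n\tilde\mu_V\bigl(\tilde\mu_{V_{i-1}}f_i-f_{i-1}\bigr)=\sum_{i=1}^n\tilde\mu_V\bigl(\mu_{V_{i-1}}(\xi_if_i)\bigr).$$
The function $\mu_{V_{i-1}}(\xi_if_i)$ depends only on the spins at $y_1,\ldots,y_{i-1}$. Since $\xi_i$ has mean zero, this function is bounded by $\delta\operatorname{osc}_{y_i}f_i$. So (5.2.3) follows from (5.2.1). ∎

**(5.3) Base $V=\emptyset$.** Here $\tilde Z_V=1$, and there is nothing else to check.

**(5.4) Induction step.** Let $x\in V$. The assumptions are invariant under translations, so we take $x=0$. Let $V'=V\setminus0$. By the induction hypothesis, Lemma 5.2 applies to $V'$ and to its subsets.

For $0\in U\subset V$, we define
$$\tilde R_U=\frac{\mathbf E_Ue^{\tilde H_U}}{\mathbf E_{U\setminus0}\,e^{\tilde H_U}}\qquad\text{and}\qquad R_U=\frac1{\rho_{U,0}}.$$
The denominator of $\tilde R_U$ is bounded away from $0$ by the induction hypothesis. As in (3.1.1), we have $\tilde R_U=\tilde\mu_{U\setminus0}\tilde G_0$. Hence
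$$\tilde R_{U'}=\tilde\mu_{U'\setminus0}\tilde R_U\quad\text{and}\quad R_{U'}=\mu_{U'\setminus0}R_U\qquad\text{for }0\in U\subset U'\subset V.\tag{5.4.1}$$
It suffices to prove that
$$|\tilde R_V-R_V|\le\frac\delta2R_V.\tag{5.4.2}$$
Indeed, $R_V\ge e^{-2\|\Phi\|_0}$, so (5.4.2) gives $\inf|\tilde Z_V|>0$. It also shows that $\tilde\rho_{V,0}/\rho_{V,0}=R_V/\tilde R_V$ is within $\delta$ of $1$.

We split $V$ into the inner, middle and outer parts
$$A=V\cap W,\qquad Y=V\cap(B\setminus W),\qquad Q=V\setminus B,$$
and let $U=A\cup Q$.

*First, we freeze the middle spins.* The inner part then interacts only weakly with the outer part. We fix a configuration $\sigma$. For $\tau\in E^A$, let $\sigma^\tau$ be obtained from $\sigma$ by replacing the spins in $A$ by $\tau$. Let
$$\tilde q(\tau)=\frac{\bigl(\mathbf E_Qe^{\tilde H_U}\bigr)(\sigma^\tau)}{\bigl(\mathbf E_Qe^{\tilde H_U}\bigr)(\sigma)},$$
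and define $q(\tau)>0$ similarly.

Replacing the spins in $A$ changes $\tilde H_U$ by $b+t+u$, where:

- $b$ comes from the terms $\Phi_X$ with $X\subset B$, and does not depend on the spins in $Q$;
- $t=\sum t_X$ comes from the terms $\Phi_X$ with $X\not\subset B$;
- $u=\sum u_X$ comes from the terms $\Psi_X$.

Only sets $X$ that meet $A$ occur, and $\|t_X\|\le2\|\Phi_X\|$, $\|u_X\|\le2\|\Psi_X\|$. Thus
$$\tilde q(\tau)=e^b\,\tilde\mu_Q\bigl(e^{t+u}\bigr),\qquad q(\tau)=e^b\,\mu_Q\bigl(e^t\bigr).$$
By (5.0.2) and (5.0.3),
$$t_*=\sum|X|^{1/2}e^{s|X|}\|t_X\|\le\frac1{50},\qquad u_*=\sum e^{s|X|}\|u_X\|\le\frac\delta{50}.$$

We expand the exponentials into products of the functions $t_X$ and $u_X$. A product indexed by $X_1,\ldots,X_l$ depends on $n\le\sum|X_i|$ spins, and $\sqrt n\le\sum|X_i|^{1/2}$. Applying (5.2.1) and (5.2.2) to each product, we get
$$\bigl|\tilde\mu_Q(e^{t+u}-e^t)\bigr|\le e^{t_*}(e^{u_*}-1),\qquad\bigl|\tilde\mu_Q(e^t)-\mu_Q(e^t)\bigr|\le2\delta t_*e^{t_*}.$$
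Since $\mu_Q(e^t)\ge e^{-t_*}$, it follows that
$$\Bigl|\frac{\tilde q(\tau)}{q(\tau)}-1\Bigr|\le e^{2t_*}\bigl(e^{u_*}-1+2\delta t_*\bigr)\le\frac\delta{15}.$$

Now $\tilde R_U(\sigma)$ is the integral of $\tilde q$ over all $\tau$, divided by its integral over the spins in $A\setminus0$ with $\tau_0=\sigma_0$. The same holds for $R_U$ and $q$. Because $q>0$, each of the two integrals has relative error at most $\delta/15$. Hence
$$|\tilde R_U-R_U|\le\frac\delta7R_U\qquad\text{for all configurations.}\tag{5.4.3}$$

*Second, we average over the middle spins.* We fix the spins outside $V'$. Then $R_U$ and $\tilde R_U$ are functions of the spins in $Y=\{y_1,\ldots,y_n\}$, where $sn\le s|B|\le1/2$.

By (5.0.1), the total oscillation of $\ln R_U$ over these spins is at most $1/10$. Since $R_V$ is an average of $R_U$, we have $R_U\le e^{1/10}R_V$. By (5.4.1), the functions
$$f_i=\mu_{V'\setminus\{y_1,\ldots,y_i\}}R_U=R_{V\setminus\{y_1,\ldots,y_i\}}$$
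obey the same upper bound. By the definition of $I_\Phi$, we have $\operatorname{osc}_{y_i}\ln f_i\le I_\Phi(y_i)$. Hence
$$\operatorname{osc}_{y_i}f_i\le e^{1/10}R_V\,I_\Phi(y_i).$$

We combine this with (5.4.1), (5.4.3), (5.2.1) and (5.2.3):
$$\begin{aligned}|\tilde R_V-R_V|&\le\bigl|\tilde\mu_{V'}(\tilde R_U-R_U)\bigr|+\bigl|\tilde\mu_{V'}R_U-\mu_{V'}R_U\bigr|\\&\le e^{1/2}e^{1/10}\Bigl(\frac\delta7+\frac\delta{10}\Bigr)R_V\le\frac\delta2R_V.\end{aligned}$$
This is (5.4.2), and Claim 5.1 is proved. ∎

**(5.5) Proof of Theorem 1.5.** We choose a finite $W\ni0$, and then a finite $B\supset W$, such that
$$\sum_{y\notin W}I_{\Phi^*}(y)\le\frac1{20}\qquad\text{and}\qquad\sum_{X\cap W\ne\emptyset,\ X\not\subset B}|X|^{1/2}\|\Phi^*_X\|\le\frac1{200}.$$
We put $\epsilon=\bigl(10^4|W||B|\bigr)^{-1}$. Let $s$, $\Phi$ and $\Psi$ be as in the theorem.

We first apply Claim 5.1 to $\Phi^*$ and the real perturbation $\Phi-\Phi^*$, with $0$ in place of $s$ and with $\delta_0=1/(100|B|)$ in place of $\delta$. We obtain
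$$\bigl|\ln\rho^\Phi_{V,0}-\ln\rho^{\Phi^*}_{V,0}\bigr|\le2\delta_0\qquad\text{for all }V\ni0.$$
Therefore
$$\sum_{y\in B\setminus W}I_\Phi(y)\le\frac1{20}+4\delta_0|B|\le\frac1{10},$$
so $\Phi$ satisfies (5.0.1).

Next we apply Claim 5.1 to $\Phi$ and $\Psi$, with the given $s$ and with $\delta=\sqrt s$. The left-hand side of (5.0.2) is at most $1/200+2|W|\epsilon\le1/100$. Conditions (5.0.3), (5.0.4) and $s\le1/(2|B|)$ hold by the choice of $\epsilon$ and $\delta$. Hence $Z_V^{\Phi+\Psi}\ne0$ for all $V$, and (5.2.1) gives the bound on expectations. ∎
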